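\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\sH}{\mathscr H}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fb}{\mathfrak b}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}

\begin{document}

\title[Multiplicity one for anisotropic Allen-Cahn]{Multiplicity One for Anisotropic Allen-Cahn Minimal Hypersurfaces without Positive Jacobi Fields}
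\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider solutions of the anisotropic Allen-Cahn equation with bounded Morse index in any dimension $n\ge3$. We prove that a smooth limit interface, compact or not, is two-sided and has multiplicity one unless its two-sided cover carries a positive Jacobi field. The exception does occur. We also prove that the limit varifold is smooth almost everywhere. In the isotropic case we obtain multiplicity one under positive Ricci curvature in every dimension $n\geq3$. The proof combines an $L^1$ bound for the mean curvature of level sets with a superlinear improvement of flatness, and needs no sheeting theorem.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

As their width tends to zero, the transition layers of the anisotropic Allen-Cahn equation approach critical points of a direction-dependent area. Several layers may collapse onto one hypersurface. We ask when this can happen for solutions of bounded Morse index.

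Let $(M^n,g)$ be a closed Riemannian manifold. Let $F:TM\to[0,\infty)$ be even and positively one-homogeneous on each fibre, and smooth and positive off the zero section. Put
\[
 \Phi=\tfrac12F^2,\qquad A=D_p\Phi,\qquad a=D_p^2\Phi,
\]
and assume that $\lambda g\le a\le\Lambda g$ off the zero section, with $\lambda>0$. For $W(s)=\frac14(1-s^2)^2$, the critical points of the energy with density
\[
 e=\e\Phi(y,\nabla u)+\e^{-1}W(u)
\]
are the weak solutions of
\begin{equation}\label{eq:AC}
 \e^2\dv A(y,\nabla u)=W'(u).
\end{equation}
All solutions in this paper satisfy $|u|\le1$. We write $\mu=e\,dV_g$ for the energy measure. The energy $\Gamma$-converges to $\sigma_W\mathcal A_F$ \cite{Bou}, where
\[
 \mathcal A_F(\Sigma)=\int_\Sigma F(y,\nu)\,d\cH^{n-1},\qquad \sigma_W=\int_{-1}^1\sqrt{2W}.
\]
A connected $F$-minimal hypersurface $\Gamma$ is a limit interface of multiplicity $m\in\mathbb N_{>0}$ for solutions $u_j$ with $\e_j\to0$ if
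\begin{equation}\label{eq:limit}
 \mu_j\rightharpoonup m\,\sigma_WF(y,\nu_\Gamma)\,\cH^{n-1}\llcorner\Gamma .
\end{equation}

In the isotropic case, limits of solutions with bounded energy and index are stationary integral varifolds, smooth outside a set of dimension at most $n-8$ \cite{HT,TW,Gua}. Guaraco, Marques and Neves \cite{GMN} showed that strictly stable closed interfaces have multiplicity one, with no index bound. Unstable interfaces can have higher multiplicity \cite{DKWY,GMN}, so there an index bound is needed. Under such a bound, Chodosh and Mantoulidis \cite{CM} proved for $n=3$ that higher multiplicity forces a positive Jacobi field. Liu, Luo, Wang, Wei, Wei and Wu \cite{LLW} recently proved a sheeting theorem for $n\le10$ and deduced multiplicity one for $3\le n\le7$, when the metric is bumpy or has positive Ricci curvature. Both works build on the analysis of interacting layers by Wang and Wei \cite{WW}. For the one-parameter min-max solutions under positive Ricci curvature, Bellettini \cite{Bel} obtained multiplicity one in all dimensions $n\ge3$.

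Less is known for general $F$. De Rosa and Pigati \cite{DRP} constructed min-max solutions and proved that they concentrate on an $F$-stationary integral varifold, leaving its regularity open. Chen and Lan \cite{CL} extended the theorem of \cite{GMN}: if $\Gamma$ is closed, two-sided and strictly $F$-stable, and the nodal sets converge to $\Gamma$, then $m=1$. Multiplicity in one-parameter min-max theory for $\mathcal A_F$ itself is studied by Jiao and Zou \cite{JZ}. We know of no result on the multiplicity of unstable anisotropic Allen-Cahn interfaces.

We need two definitions. Let $\widetilde\Gamma$ be $\Gamma$ if $\Gamma$ is two-sided, and its two-sided double cover otherwise. An \emph{$F$-Jacobi field} is a solution of the linearized $F$-minimal surface equation. If $\widetilde\Gamma$ is compact, it has a positive $F$-Jacobi field exactly when the first eigenvalue of the second variation is zero. If it is noncompact, it has one exactly when it is $F$-stable, by the exhaustion argument of \cite{FCS}.

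The \emph{Morse index} $\ind(u)$ is the index, on compactly supported functions, of
\[
 Q_u(\varphi)=\int \e\,a(y,\nabla u)[\nabla\varphi,\nabla\varphi]+\e^{-1}W''(u)\varphi^2,
\]
where we set $a(y,0)=\Lambda g$. This convention makes an index bound as weak a hypothesis as possible. In particular, let $u$ be a $C^1$ limit of critical points of index at most $I$ for mollifications of $\Phi$, as in \cite{DRP}. The upper limit of their second variations is at most $Q_u$, so $\ind(u)\le I$.

\begin{theorem}\label{thm:main}
Let $u_j$ solve \eqref{eq:AC} in an open set $\Omega\subset M$ with $\e=\e_j\to0$. Let $\Gamma$ be a smooth, connected, embedded $F$-minimal hypersurface which is a relatively closed subset of $\Omega$, and suppose that \eqref{eq:limit} holds in $\Omega$. Assume that $\widetilde\Gamma$ has no positive $F$-Jacobi field, and that either
\begin{enumerate}
\item[(a)] $n\ge3$ and $\sup_j\ind(u_j)<\infty$; or
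\item[(b)] $n\geq2$, $\widetilde\Gamma$ is compact and $F$-stable, and in a neighborhood of $\Gamma$ the sets $\{u_j=0\}$ converge to $\Gamma$ in the Hausdorff distance.
\end{enumerate}
Then $\Gamma$ is two-sided and $m=1$.
\end{theorem}

For two-sided $\Gamma$, case (b) is the theorem of \cite{CL}, of which we give a different proof. The new case is (a). It assumes neither stability, compactness or two-sidedness of $\Gamma$, nor convergence of the nodal sets. Neither the index bound nor the hypothesis on Jacobi fields can be dropped; see Remark~\ref{rem:sharp}.

The same method shows that Theorem~\ref{thm:main} applies to almost all of a limit varifold $V$. Let $\reg V$ be the set of points near which $V$ is a positive integer multiple of a smooth embedded $F$-minimal hypersurface.

\begin{theorem}\label{thm:reg}
Let $n\ge3$, and let $u_j$ solve \eqref{eq:AC} on $M$ with $\e_j\to0$ and bounded Morse index. Suppose that $\mu_j\rightharpoonup\sigma_WF(y,\nu)\|V\|$ for an $F$-stationary integral varifold $V$. Then $\|V\|(M\setminus\reg V)=0$. Each component of $\reg V$ is two-sided and has multiplicity one, unless its two-sided cover carries a positive $F$-Jacobi field.
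\end{theorem}

By \cite{DRP}, the hypotheses hold along a subsequence of the min-max solutions constructed there. We do not estimate the dimension of the singular set. In the isotropic case that dimension is known, and we can remove the restriction $n\le7$ from the positive Ricci case of \cite[Theorem~1.4]{LLW}, for our potential $W$.

\begin{corollary}\label{cor:ric}
Let $n\ge3$, $F=|\cdot|_g$ and $\operatorname{Ric}_g>0$. Every nonzero limit varifold of solutions on $M$ with bounded energy and bounded Morse index has multiplicity one, and its regular part is two-sided.
\end{corollary}

We outline the proof of case (a) for unstable $\Gamma$. We sharpen the Modica-type bound of \cite{DRP} by a factor $\e$. Together with stability away from finitely many points, this shows that a typical level set has anisotropic mean curvature $O(\e)$ in $L^1$. Let $\fE$ be the squared $L^2$ distance of the energy from an almost minimal graph. Outside a set of area $O(\fE)$, the level set consists of ordered sheets which solve the Jacobi equation up to an error $O(\fE)$. On an unstable domain such sheets must be $O(\fE)$ apart. Hence one new graph approximates all of them, with excess $O(\fE^{1+1/n}+\e)$. Iteration confines the energy to distance $O(\e)$ from a graph, which leaves room for only one layer.

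Several ingredients have isotropic antecedents. Testing stability with the horizontal gradient is due to Tonegawa \cite{Ton}, after Schoen and Simon \cite{SS}, and is central in \cite{FSS,LLW}. The identity obtained by testing with $\sqrt{2W(u)}$ appears in \cite{LZ}, along with pointwise Harnack bounds for the Modica deficit of entire solutions. Weighted $O(\e^2)$ discrepancy estimates and a superlinear bound for the nongraphical region are proved in \cite{LLW}. The use of the gap between the outermost sheets comes from \cite{CM}. Our iteration replaces the sheeting theorem and the Toda system, and so has no upper bound on the dimension.

Section~2 contains the gradient bound and the mean curvature estimate. Section~3 controls tilt and curvature by the height. Section~4 carries out the iteration, and Section~5 proves the results stated above.

\section{Preliminaries}

We identify vectors with covectors. In local coordinates $y$ we regard $F,\Phi,A,a$ as functions of $(y,p)$, and write $dV_g=\exp(l)\,dy$, so that $\dv Y=\partial_iY^i+l_iY^i$. A lower index on $\Phi$ or $A$ denotes a derivative in $y$ with $p$ frozen. Integrals over open sets are taken with respect to $dV_g$. We put $k=n-1$. The constants $C,c>0$ do not depend on $\e$ or $u$, and $\e$ is always small.

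A solution belongs to $C^{1,\alpha}_{\rm loc}$, with uniform bounds at scale $\e$, and is smooth on $\{Du\ne0\}$; see \cite[Lemma~2.3]{CL} and \cite[Section~3]{DRP}. Difference quotients give $u\in H^2_{\rm loc}$. Since $D^2u=0$ a.e.\ on $\{Du=0\}$, the equation can be differentiated once with our convention for $a$. We discard the constants $\pm1$, so that $|u|<1$ by the strong maximum principle. Set
\begin{gather*}
 \psi(s)=\sqrt{2W(s)}=\frac{1-s^2}{\sqrt2},\qquad w=\sqrt2\,\e\operatorname{artanh}u,\\
 q=1-F(y,Dw)^2,\qquad \xi=\frac{W(u)}\e-\e\Phi(y,Du)=\frac{\psi^2q}{2\e},
\end{gather*}
where $\psi=\psi(u)$. Then $Du=\psi Dw/\e$, and \eqref{eq:AC} becomes
\begin{equation}\label{eq:w}
 \e\dv A(y,Dw)=-\sqrt2\,uq .
\end{equation}

\begin{lemma}\label{lem:modica}
On each compact subset of the domain, $q\ge-C\e^2\psi^{-1/2}$. In particular, $\xi\ge-C\e$.
\end{lemma}

\begin{proof}
Evaluate $F,A,a$ at $Dw$, and put $P=-q=F^2-1$ and $\cL=\dv(aD\,\cdot\,)$. On $\{Dw\ne0\}$, homogeneity gives
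$\cL w_i=\partial_i(\dv A)+O(F+|D^2w|)$. Since $\frac12\partial_jP=A^iw_{ij}+\Phi_j$, it follows that
\[
 \tfrac12\cL P=A\cdot D(\dv A)+a^{ij}a^{rs}w_{ir}w_{js}+O(F^2+F|D^2w|).
\]
By \eqref{eq:w} and ellipticity,
\begin{equation}\label{eq:bochner}
 \tfrac12\cL P\ge\frac{\sqrt2\,u}{\e}A\cdot DP+\frac{(1-u^2)F^2}{\e^2}P+c|D^2w|^2-CF^2 .
\end{equation}

Let $0\le\zeta\le1$ be a smooth cutoff, and suppose that $\zeta^2\psi^{1/2}P$ has a positive maximum. At the maximum point $F>1$, so $w$ is smooth nearby. With $\omega=-\log\psi$, we have at that point
\[
 D\omega=\frac{\sqrt2\,u}{\e}Dw,\qquad
 \cL\omega=\frac{2u^2P+(1-u^2)F^2}{\e^2},\qquad
 \frac{DP}P=\frac{D\omega}2-\frac{2D\zeta}\zeta .
\]
We use $\cL\log(\zeta^2\psi^{1/2}P)\le0$, $P<F^2$ and $a[Dw,Dw]=F^2$ to get
\[
 \frac{\cL P}P\le\frac{(1+2u^2)F^2}{2\e^2}
 +C\Big(\frac F{\e\zeta}+\frac1{\zeta^2}+\frac{|D^2w|}{F\zeta}\Big).
\]
On the other hand, \eqref{eq:bochner} gives
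\[
 \frac{\cL P}P\ge\frac{2F^2}{\e^2}-\frac{CF}{\e\zeta}+\frac{2c|D^2w|^2-CF^2}P .
\]
Young's inequality absorbs the Hessian term and leaves
\[
 \frac{F^2}{2\e^2}\le C\Big(\frac{F^2}P+\frac F{\e\zeta}+\frac1{\zeta^2}\Big).
\]
Thus $P\le C\e^2$ or $\zeta F\le C\e$. In both cases the maximum is at most $C\e^2$.
\end{proof}

Given a compact set $\cK$, we shall use the following hypothesis, on whose data the constants may depend.
\begin{enumerate}
\item[(S)] $\cK$ is covered by a fixed finite family of open balls. The solution $u$ is stable in each ball, and its energy on their union is at most $E_0$.
\end{enumerate}
Put
\[
 T=\cK\cap\{|u|\le\tfrac12\},\qquad T^*=T\cap\{q<\tfrac34\}.
\]
Near $T^*$ the level sets of $u$ are smooth, with anisotropic mean curvature $H=\dv D_pF(y,Du)$. On $T^*$, both $|Du|$ and $e$ are comparable to $1/\e$.

\begin{lemma}\label{lem:H}
Under \textup{(S)},
\[
 |T|\le C\e,\qquad \int_T|q|\le C\e^3,\qquad \int_{T^*}\big(|Dq|+|H|\big)\le C\e^2 .
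\]
\end{lemma}

\begin{proof}
The first bound follows from the energy bound. Since $a(y,Du)Du=A(y,Du)$, $W=\psi^2/2$ and $\psi''=-\sqrt2$, the equation gives
\[
 Q_u(\psi\varphi)=\e\int\psi^2a[D\varphi,D\varphi]-2\sqrt2\int\varphi^2\psi\,\xi .
\]
Also $\int\psi^2\le C\e$. Stability and Lemma~\ref{lem:modica} therefore imply
\begin{equation}\label{eq:q}
 \int_{\cK'}\psi^3\big(|q|+\e^2\big)\le C\e^3
\end{equation}
on a fixed compact neighborhood $\cK'$ of $\cK$. This proves the second bound.

Let $y_0\in T$. By Lemma~\ref{lem:modica}, $F(y,Dw)\le2$ wherever $\psi\ge\e$. A continuity argument shows that $\psi\ge c$ on $B_{4\e}(y_0)$. Hence, for a large constant $C_1$,
\[
 v=\min\{q,\tfrac34\}+C_1\e^2\ge\e^2\qquad\text{on }B_{4\e}(y_0).
\]
Rescale this ball to $B_4$. By \eqref{eq:bochner}, $q+C_1\e^2$ satisfies
\[
 -\dv(aDv)+\mathbf b\cdot Dv+Cv\ge0,\qquad |\mathbf b|\le C,
\]
on $\{q<\frac78\}$. Positive constants satisfy this inequality too, so $v$ is a weak supersolution on all of $B_4$. Testing with $\zeta^2v^{-1/n}$ gives
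\[
 \int_{B_1}v^{-1-1/n}|Dv|^2\le C\int_{B_2}v^{1-1/n}.
\]
The weak Harnack inequality \cite[Theorem~8.18]{GT} gives $\|v\|_{L^{1+1/n}(B_2)}\le C\inf_{B_1}v$. By Cauchy--Schwarz, $\int_{B_1}|Dv|\le C\inf_{B_1}v\le C\int_{B_1}v$.

We scale back, sum over a cover of $T$ with bounded overlap, and use \eqref{eq:q}. This gives $\int_{T^*}|Dq|\le C\e^2$. Finally, $A=FD_pF$ and \eqref{eq:w} imply $|H|\le C(|q|/\e+|Dq|)$ on $T^*$.
\end{proof}

For $|b|\le\frac12$, define the smooth hypersurfaces
\[
 S_b=\{u=b,\ q<\tfrac34\},\qquad S_b^*=\{u=b,\ q<\tfrac12\}.
\]
Any one of them controls the whole energy.

\begin{lemma}\label{lem:transfer}
Assume \textup{(S)}. For $|b|\le\frac12$ and every Lipschitz function $\varphi\ge0$ supported in $\cK$,
\[
 \int\varphi\,e\le C\int_{S_b^*}\varphi\,d\cH^k+C\e\sup\big(\varphi+|D\varphi|\big).
\]
\end{lemma}

\begin{proof}
Let $h(s)=s$ for $|s|\le\frac12$ and $h(s)=\operatorname{sgn}(s)(1-|s|)$ otherwise. Then $W'h\le0$, and for $|s|>\frac12$ we have $h'=-1$ and $W'h\le-\frac34W$. Also $|h(u)||Du|\le Ce$. Testing \eqref{eq:AC} with $\varphi h(u)$ gives
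\[
 \int\varphi\,e\le C\int_T\varphi\,e+C\e\sup|D\varphi| .
\]
Choose a smooth $0\le\vartheta\le1$ with $\vartheta(q)=1$ for $q\le\frac14$ and $\vartheta(q)=0$ for $q\ge\frac12$. Put $I(b)=\int_{S_b^*}\varphi\,\vartheta(q)F(y,\nu)\,d\cH^k$. On $T$ we have $e\le C/\e$ and $1\le\vartheta(q)+4|q|$. The coarea formula and Lemma~\ref{lem:H} yield
\[
 \int_T\varphi\,e\le C\int_{-1/2}^{1/2}I(b')\,db'+C\e^2\sup\varphi .
\]
Apply the divergence theorem to $\varphi\,\vartheta(q)D_pF(y,Du)$ between the levels $b$ and $b'$. By Lemma~\ref{lem:H} again,
\[
 |I(b)-I(b')|\le C\int_{T^*}\big(|D\varphi|+\varphi|Dq|+\varphi|H|\big)\le C\e\sup\big(\varphi+|D\varphi|\big).\qedhere
\]
\end{proof}

\section{Stability and curvature estimates}

Near a two-sided hypersurface $\Sigma$, let $\tau$ be the signed solution of $F(y,D\tau)=1$ with $\tau=0$ on $\Sigma$. It is given by the method of characteristics, as in \cite[Lemma~3.2]{CL}. The integral curves of $A(y,D\tau)$ define \emph{Fermi coordinates} $(y',\tau)$. Write $p=(p',p_n)$, $A=(A',A^n)$ and $Du=(D'u,u_\tau)$. Greek indices are horizontal.

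In these coordinates $A(y,0,1)=\partial_\tau$. Since $F$ is even, $\Psi=\Phi-\frac12p_n^2$ vanishes to second order on $\{p'=0\}$. Therefore
\begin{equation}\label{eq:Psi}
 |\Psi|+|p'||D_{p'}\Psi|+|p||\partial_{p_n}\Psi|\le C|p'|^2,\qquad A'\cdot p'\ge c|p'|^2 .
\end{equation}
The first bound also holds for the $y$-derivatives of $\Psi$ of order at most two. The function $l_\tau=\dv A(y,D\tau)$ is the anisotropic mean curvature of the level sets of $\tau$.

Let $\Gamma$ be two-sided and $F$-minimal. We reserve $(x,t)$ for its Fermi coordinates and put $\pi(x,t)=x$. On $\Gamma$ we use the measure $dx=F(x,\nu_\Gamma)\,d\cH^k$, so that $dV_g=dx\,dt$ along $\Gamma$. The graph $\Sigma_f=\{t=f(x)\}$ has area $\int\cF(x,f,\nabla f)\,dx$ for a smooth function $\cF(x,t,z)$. Its Euler--Lagrange operator
\[
 \sH(f)=\cF_t-\dv\cF_z
\]
is a smooth positive multiple of the anisotropic mean curvature of $\Sigma_f$. The linearization has the form $L_f=-\dv(a_f\nabla\,\cdot\,)+\gamma_f$. The Jacobi operator is $L=L_0$, and
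\[
 a_0=D^2_{p'}\Phi(x,0;0,1),\qquad \gamma_0=l_{tt}(x,0).
\]

We work in a fixed thin tube over a compact part of $\Gamma$. The function $f$ is smooth, and $\|f\|:=\|f\|_{C^{6,1/2}}$ is small. From now on $\tau$ refers to $\Sigma_f$. The Fermi coordinates of $\Sigma_f$ cover the tube with uniform bounds, and $|\tau|$ is comparable to $|t-f(x)|$. For an open subset $O$ of the tube, put $h_O=\|\sH(f)\|_{C^1(\pi O)}$. Comparing the point $(x,t)$ with $(x,f(x))$ gives
\begin{equation}\label{eq:l}
 |l_\tau|+|D'l_\tau|\le C(|\tau|+h_O)\qquad\text{in }O.
\end{equation}

By \eqref{eq:AC}, $\partial_ie=\e\Phi_i+\e\dv(u_iA)$. Thus, for compactly supported Lipschitz vector fields $Y$,
\begin{equation}\label{eq:stress}
 \int e\dv Y-\e A^iu_j\partial_iY^j+\e Y^j\Phi_j=0 .
\end{equation}
For $Y=\chi\partial_\tau$ this reads
\begin{equation}\label{eq:vertical}
 \int\chi_\tau(\xi+\e A'\cdot D'u)-\e u_\tau A'\cdot D'\chi+\chi(l_\tau e+\e\Psi_\tau)=0 .
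\end{equation}

\begin{lemma}\label{lem:tilt}
For Lipschitz $\varphi$ with compact support in $O$,
\[
 \int\varphi^2\big(|\xi|+\e|D'u|^2\big)\le C\int(\varphi^2+|D\varphi|^2)\tau^2e+C\int\varphi^2(h_O^2e+\e).
\]
No stability is needed, and $C$ does not depend on $\varphi$ or $O$.
\end{lemma}

\begin{proof}
Take $\chi=\varphi^2\tau$ in \eqref{eq:vertical}, and let $Z=|\xi|+\e|D'u|^2\le Ce$. By Lemma~\ref{lem:modica} and \eqref{eq:Psi}, $\xi+\e A'\cdot D'u\ge cZ-C\e$. By \eqref{eq:Psi} and \eqref{eq:l}, the remaining terms are bounded by
\[
 C|\varphi\tau|(|\varphi|+|D\varphi|)\sqrt{Ze}+C\varphi^2(\tau^2+h_O^2)e .
\]
Young's inequality completes the proof.
\end{proof}

Let $\II$ be the second fundamental form of the level sets of $u$. Let $\varrho$ be the sine of the angle between $\nabla u$ and $\nabla\tau$, which is comparable to $|D'u|/|Du|$. On $T^*$ we define the bounded smooth function
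\[
 \fd=\tau^2+\varrho^2+q^2 .
\]
The letter $N$ denotes an exponent depending only on $n$, which we may increase finitely many times.

\begin{lemma}\label{lem:level}
Let $n\ge3$ and assume \textup{(S)}. Let $O'\subset O\subset\cK$ be open, with $\dist(O',M\setminus O)\ge\delta$ and $0<\delta\le1$. Let $X\subset O$ be a Borel set, and let
\[
 \fE\ge\int_O\tau^2e+h_O^2+\e .
\]
There is $b\in(-\frac12,\frac12)$ such that $S=S_b\cap O'$ and $S^*=S_b^*\cap O'$ satisfy $\cH^k(S)\le C$, $\cH^k(S\cap X)\le C\mu(X)$, and
\begin{gather}
 \int_S\fd\,(1+|\II|)+|H|+|Dq|\le C\delta^{-N}\fE,\label{eq:level}\\
 \|\tau\|^2_{L^{2k/(k-1)}(S^*)}\le C\delta^{-N}\fE .\label{eq:MS}
\end{gather}
\end{lemma}

\begin{proof}
Let $\varphi$ be supported in the intersection of $O$, a Fermi chart and a ball of stability. Differentiating \eqref{eq:AC} in $y^\alpha$ gives
\[
 Q_u(u_\alpha,\chi)=\e\int l_{i\alpha}A^i\chi-A^i_\alpha\partial_i\chi ,
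\]
where $Q_u(\cdot,\cdot)$ is the bilinear form. Take $\chi=\varphi^2u_\alpha$. The only term containing second derivatives of $u$ involves
\[
 A^i_\alpha u_{i\alpha}=\partial_\alpha\big[\Psi_\alpha(y,Du)\big]-\Psi_{\alpha\alpha}(y,Du),
\]
and we integrate it by parts. With \eqref{eq:Psi} and \eqref{eq:l}, we obtain
\begin{equation}\label{eq:schoen}
 \sum_\alpha Q_u(\varphi u_\alpha)\le C\int(\varphi^2+|D\varphi|^2)\,\e|D'u|^2+C\int\varphi^2(\tau^2+h_O^2)e .
\end{equation}
Since $Q_u(\varphi|D'u|)\ge0$, the right side also bounds
\begin{gather*}
 \sum_\alpha Q_u(\varphi u_\alpha)-Q_u(\varphi|D'u|)=\e\int\varphi^2R,\\
 R=\sum_\alpha a[Du_\alpha,Du_\alpha]-a\big[D|D'u|,D|D'u|\big].
\end{gather*}
Here $|D'u|$ is the Euclidean norm in the chart.

At a point where $D'u\ne0$, let $e_1,\dots,e_{k-1}$ be an orthonormal basis of the horizontal vectors orthogonal to $D'u$. Then $R\ge c\sum_i|D^2u\,e_i|^2$. These vectors are tangent to the level set, so $R$ controls every tangential entry of $D^2u$ except one diagonal entry. That entry is controlled by the identity $H=F_{p_ip_j}u_{ij}+O(1)$, because $D^2_pF$ has kernel spanned by $Du$ and is positive definite on the tangent space. Almost everywhere on $\{D'u=0\}$ we have $D(D'u)=0$. Consequently, for a large constant $C_2$, the function $\fb=(|\II|-C_2(1+|H|))_+$ satisfies
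\[
 |Du|^2\fb^2\le CR\qquad\text{a.e. on }\{Du\ne0\}.
\]

Let $O''$ be the $\delta/3$-neighborhood of $O'$. We combine \eqref{eq:schoen}, a partition of unity, and Lemmas~\ref{lem:tilt} and~\ref{lem:H}. By the coarea formula,
\[
 \int_{-1/2}^{1/2}\int_{S_b\cap O''}\big(\fd+\fb^2+|H|+|Dq|\big)\,d\cH^k\,db\le C\delta^{-N}\fE .
\]
Likewise, the integrals in $b$ of $\cH^k(S_b\cap O)$ and $\cH^k(S_b\cap X)$ are at most $C$ and $C\mu(X)$. Chebyshev's inequality provides one level $b$ for all three bounds. Since $\fd$ is bounded, $\fd|\II|\le C(\fd+|H|+\fb^2)$. This proves \eqref{eq:level}, even on $S_b\cap O''$.

For \eqref{eq:MS}, embed $M$ isometrically in a Euclidean space. The Michael--Simon inequality \cite{MS} gives, for compactly supported Lipschitz functions $v$ on $S_b$,
\[
 \|v\|_{L^{k/(k-1)}(S_b)}\le C\int_{S_b}|\nabla v|+(1+|\II|)|v| .
\]
Take $v=\zeta\,\vartheta_1(q)\,\tau^2$, where $\zeta$ is a cutoff between $O'$ and $O''$, and $\vartheta_1$ is a cutoff between $\{q\le\frac12\}$ and $\{q<\frac23\}$. Since $|\nabla\tau^2|\le C|\tau|\varrho\le C\fd$ along $S_b$, the right side is at most $C\delta^{-N}\fE$.
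\end{proof}

\section{Improvement of flatness}

In this section $n\ge3$. Fix smooth connected domains $D_0\Subset D'\Subset\Gamma$ with nonempty boundaries, such that the Dirichlet problem for $L$ on $D'$ is nondegenerate. For small fixed $d_0,\rho>0$ and $0\le r\le1$, put
\[
 D_r=\{x\in D_0:\dist(x,\partial D_0)>rd_0\},\qquad
 \Omega_r=D_r\times\{|t|<(2-r)\rho\}.
\]
The domains $D_r$ are connected and uniformly smooth. We assume (S) with $\cK=\overline{\Omega}_0$, and $\mu(\Omega_1)\ge1/E_0$.

Let $\kappa\ge\e$, and let $\eta>0$ be a sufficiently small constant. We assume one of the following.
\begin{enumerate}
\item[(U)] The first Dirichlet eigenvalue of $L$ on $D_1$ is negative. In this case we put $X=\emptyset$.
\item[(R)] The operator $L$ has no zeroth-order term. For some continuous function $h$, the set $X=\{(x,t)\in\Omega_0:|t-h(x)|>\kappa/2\}$ satisfies $\mu(X)\le\eta$.
\end{enumerate}
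For $f\in C_c^\infty(D_0)$, define the excess
\[
 \fE(f,r)=\int_{\Omega_r}(t-f(x))^2e+\|\sH(f)\|^2_{C^{4,1/2}(D_r)}+\kappa .
\]

The estimates of Sections~2 and~3 depend on $g$ and $F$ only through ellipticity and finitely many derivatives. The proofs below use that $L_f$ is close to $L$, but not that $\sH(0)=0$. They therefore hold, with the same constants, for all pairs $(g,F)$ in a small $C^\infty$ neighborhood of the given one, with the coordinates $(x,t)$ and the measure $dx$ kept fixed. This remark and case (R) are needed only for Theorem~\ref{thm:reg}.

\begin{lemma}\label{lem:step}
Let $f\in C_c^\infty(D_0)$, $0\le r<r+\delta\le1$ and $\fE=\fE(f,r)$. Suppose that $\|f\|\le\eta$ and $\delta^{-N}\fE^{1/2}\le\eta$. Then there is $f'\in C_c^\infty(D_0)$ with $\|f'-f\|\le C\delta^{-N}\fE^{1/2}$ and
\[
 \int_{\Omega_{r+\delta}}|t-f'|\,e\le C\delta^{-N}\fE,\qquad
 \fE(f',r+\delta)\le C\delta^{-N}\big(\fE^{1+1/n}+\kappa\big).
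\]
The constants do not depend on $\kappa$ or $h$.
\end{lemma}

\begin{proof}
Write $E$ for any quantity of the form $C\delta^{-N}\fE$. Put $r_i=r+i\delta/5$ and $D=D_{r_1}$. Let $S$ and $S^*$ be given by Lemma~\ref{lem:level} with $O=\Omega_r$ and $O'=\Omega_{r_1}$.

\smallskip
\emph{Step 1. The sheets.}
Fix $s_0>0$ so small that the following holds wherever $\fd\le2s_0$: we have $|q|\le\frac12$ and $|t|<\rho/2$, and the tangent plane of $S$ has slope at most one over $\Gamma$. Along $S$,
\[
 |\nabla\fd|\le C(1+|\II|+|Dq|).
\]
By \eqref{eq:level}, the coarea formula and Sard's theorem, $\fd|_S$ has a regular value $s\in(s_0,2s_0)$ with $\cH^{k-1}(S\cap\{\fd=s\})\le E$. Put
\[
 G=S\cap\{\fd<s\},\qquad K=\pi(S\cap\{\fd=s\}).
\]
Then $\cH^k(S\setminus G)\le E$ and $\cH^{k-1}(K)\le E$.

The map $\pi:S\cap\{\fd\le s\}\to D$ is proper and has invertible differential. Hence $K$ is closed in $D$, and over each component of $D\setminus K$ the set $G$ is a finite union of disjoint smooth graphs. Let $\cN(x)$ be their number. Stokes' theorem on $G$, oriented locally by $\pi$, shows that $\cN$ has total variation at most $E$ in $D$. By the Poincar\'e inequality, an integer median $\ell$ of $\cN$ satisfies
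\[
 \int_D|\cN-\ell|\le E,\qquad \ell\le C .
\]
Let $G_0$ be the part of $G$ over $\{\cN=\ell\}\setminus K$. Since $\cN\le(\ell+1)|\cN-\ell|$ where $\cN\ne\ell$, we have
\begin{equation}\label{eq:rest}
 \cH^k(S\setminus G_0)\le E .
\end{equation}
If $\ell=0$, then \eqref{eq:rest} and Lemma~\ref{lem:transfer} give $\mu(\Omega_1)\le E$, which is impossible for small $\eta$. So $\ell\ge1$.

Write $G_0$ as the union of the graphs of $f+v_1<\dots<f+v_\ell$, and extend each $v_i$ by zero to the rest of $D\setminus K$. The functions $v_1\le\dots\le v_\ell$ are smooth on $D\setminus K$. On $G_0$ we have $|v_i|+|\nabla v_i|\le C\fd^{1/2}$. Thus \eqref{eq:level} and the bound $|\{\cN\ne\ell\}|\le E$ give
\begin{equation}\label{eq:vi}
 \int_{D\setminus K}v_i^2+|\nabla v_i|^2+|\sH(f+v_i)|\le E .
\end{equation}

\smallskip
\emph{Step 2. The linearized equation.}
Let $Y$ be a bounded vector field with compact support in $D$, which is $C^1$ with integrable divergence on $D\setminus K$. Then
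\begin{equation}\label{eq:parts}
 \Big|\int_{D\setminus K}\dv Y\Big|\le C\sup|Y|\,\cH^{k-1}(K).
\end{equation}
To see this, cover $K\cap\spt Y$ by finitely many small balls that nearly realize its Hausdorff measure, cut $Y$ off on these balls, and let their radii tend to zero.

Let $\varphi\in C_c^\infty(D)$. Apply \eqref{eq:parts} to $\varphi\cF_z$, evaluated along $f+v_i$. With \eqref{eq:vi}, this gives
\[
 \Big|\int_{D\setminus K}\cF_z\cdot\nabla\varphi+\cF_t\varphi\Big|\le E\sup|\varphi| .
\]
Expand the integrand about $f$. By \eqref{eq:vi}, the quadratic remainder contributes at most $E\|\varphi\|_{C^1}$. In the linear part, move the derivative off $v_i$ by applying \eqref{eq:parts} to $v_i(\cF_{zz}\nabla\varphi+\cF_{zt}\varphi)$. We obtain
\begin{equation}\label{eq:lin}
 \Big|\int_Dv_iL_f\varphi+\sH(f)\varphi\Big|\le E\|\varphi\|_{C^1}.
\end{equation}
By density, this holds for compactly supported $\varphi\in W^{2,p}(D)$, where we fix $p>k$.

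\smallskip
\emph{Step 3. The gap.}
Put $d=v_\ell-v_1\ge0$. We claim that
\begin{equation}\label{eq:gap}
 \int_{D_{r_2}}d\le E .
\end{equation}
Let $\phi\in W^{2,p}(D)$ be positive in $D$ and zero on $\partial D$. Let $\beta$ be smooth and convex, with $\beta=0$ on $(-\infty,1]$ and $\beta'=1$ on $[3,\infty)$. For $\theta>0$, the function $\varphi=\theta\beta(\phi/\theta)$ has compact support, and
\[
 \|\varphi\|_{C^1}\le C\|\phi\|_{C^1},\qquad -L_f\varphi\ge-\beta'(\phi/\theta)L_f\phi-C\theta .
\]
Subtract \eqref{eq:lin} for $i=1$ and $i=\ell$, and let $\theta\to0$. Since $d\ge0$, we get
\begin{equation}\label{eq:test}
 \int_Dd\,(-L_f\phi)\le E\|\phi\|_{C^1}.
\end{equation}

In case (U), let $\phi$ be the first Dirichlet eigenfunction of $L_f$ on $D$, with $\max\phi=1$. Its eigenvalue is at most $-c$, and $\|\phi\|_{C^1}\le C$. By the Harnack inequality and the Hopf lemma, $\phi\ge c\dist(\cdot,\partial D)$. Hence \eqref{eq:test} gives \eqref{eq:gap}.

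In case (R), we have $d\le\kappa$ outside $K\cup\pi(S\cap X)$, a set of measure at most $C\eta$. So $Z=\{d\le\kappa\}$ has measure at least $|D|/2$. The operator $L_f$ is coercive on $D$, and its Green function is at least $c\dist(x,\partial D)\dist(x',\partial D)$. Solve $L_f\phi_1=\mathbf 1_Z$ and $L_f\phi_2=1$ with zero boundary values. Then
\[
 \phi_1\ge c\dist(\cdot,\partial D),\qquad \phi_2\le C\dist(\cdot,\partial D),
\]
so $\phi=C_3\phi_1-\phi_2$ is positive for a large constant $C_3$. Now \eqref{eq:test} gives $\int_Dd\le C_3\kappa|D|+E$. Since $\kappa\le\fE$, this proves \eqref{eq:gap}.

\smallskip
\emph{Step 4. The new graph.}
By \eqref{eq:lin} and the Hahn--Banach theorem, the functional $\varphi\mapsto\int v_1L_f\varphi+\sH(f)\varphi$ extends from $C_c^\infty(D)$ to $C^1(\overline{D'})$ with norm at most $E$. The Dirichlet inverse of $L_f$ on $D'$ maps $L^p$ boundedly into $C^1$. Composing the two, we find $z\in L^{p'}(D')$ with $\|z\|_{L^{p'}}\le E$ such that the functional equals $\int zL_f\varphi$ on $C_c^\infty(D)$.

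Thus $v=v_1-z$ solves $L_fv=-\sH(f)$ in $D$ in the sense of distributions, and is smooth. By \eqref{eq:vi}, \eqref{eq:gap} and interior estimates,
\[
 \|v\|_{C^{6,1/2}(D_{r_2})}\le C\delta^{-N}\fE^{1/2},\qquad
 \|v_i-v\|_{L^1(D_{r_2})}\le E\quad(1\le i\le\ell).
\]
Set $f'=f+\zeta v$, where $\zeta\in C_c^\infty(D_{r_2})$ equals one on $D_{r_3}$. Then $\|f'-f\|\le C\delta^{-N}\fE^{1/2}$. The map $\sH$ is smooth from $C^{6,1/2}$ to $C^{4,1/2}$, and $\sH(f)+L_fv=0$. Hence
\begin{equation}\label{eq:newH}
 \|\sH(f')\|_{C^{4,1/2}(D_{r_3})}\le E .
\end{equation}

\smallskip
\emph{Step 5. The gain.}
Let $S'=S^*\cap\Omega_{r_3}$. On the $i$-th sheet of $G_0$ over $D_{r_3}$ we have $t-f'=v_i-v$. So \eqref{eq:rest} and Step~4 give the first of the bounds
\[
 \|t-f'\|_{L^1(S')}\le E,\qquad \|t-f'\|^2_{L^{2k/(k-1)}(S')}\le E .
\]
The second follows from \eqref{eq:MS}, the bound on $f'-f$, and $\cH^k(S)\le C$. Since $\frac12=\frac1n+(1-\frac1n)\frac{k-1}{2k}$, H\"older's inequality yields
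\[
 \|t-f'\|^2_{L^2(S')}\le E^{2/n}E^{1-1/n}=E^{1+1/n}.
\]
Let $\chi$ be a cutoff between $\Omega_{r+\delta}$ and $\Omega_{r_3}$. Apply Lemma~\ref{lem:transfer} to $\chi|t-f'|$ and to $\chi(t-f')^2$. In each case the error is at most $C\e/\delta\le C\kappa/\delta$. Together with \eqref{eq:newH}, this proves the lemma.
\end{proof}

\begin{proposition}\label{prop:trap}
There is $\eta_1>0$, independent of $\kappa$ and $h$, with the following property. If $\fE(0,0)\le\eta_1$, then some $f\in C_c^\infty(D_0)$ satisfies
\[
 \|f\|\le C\fE(0,0)^{1/2},\qquad \fE(f,1)+\int_{\Omega_1}|t-f|\,e\le C\kappa .
\]
\end{proposition}

\begin{proof}
Starting from $f=0$ and $r=0$, apply Lemma~\ref{lem:step} repeatedly with $\delta_i=2^{-i-2}$. Let $\fE_i$ be the successive excesses. As long as $\fE_i^{1+1/n}>\kappa$, we have
\[
 \fE_{i+1}\le C_4^{\,i+1}\fE_i^{1+1/n},
\]
where we may take $C_4\ge4^{N+1}$. If $\eta_1\le C_4^{-n(n+1)}$, induction gives $\fE_i\le C_4^{-ni}\fE_0$. Hence $\sum_i\delta_i^{-N}\fE_i^{1/2}\le C\fE_0^{1/2}$, and the hypotheses of the lemma persist if $\eta_1$ is small.

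Because $\fE_i\ge\kappa$, after finitely many steps we reach $\fE_i^{1+1/n}\le\kappa$, with $r\le\frac12$. The excess is nonincreasing in $r$, so we may take $r=\frac12$. One more step with $\delta=\frac14$ brings the excess down to $C\kappa$. A last step with $\delta=\frac14$ gives the $L^1$ bound.
\end{proof}

\section{Proofs of the main results}

In the next two lemmas $\Gamma$ is two-sided and \eqref{eq:limit} holds. Let $\Theta(s)=\int_0^s\psi$. Since $|D\Theta(u)|\le Ce$ and $\int W(u_j)\to0$ locally, a subsequence of $u_j$ converges in $L^1_{\rm loc}$. The limit equals a constant $u_\pm\in\{-1,1\}$ on each side of $\Gamma$ in a tubular neighborhood.

\begin{lemma}\label{lem:one}
Let $B\Subset\Gamma$ be a ball, and let $\rho>0$ be small. Suppose that $f_j\to0$ uniformly on $B$, and that
\[
 \int_{B\times(-\rho,\rho)}|t-f_j|\,d\mu_j\le C\e_j .
\]
Then $m=1$ and $u_+=-u_-$.
\end{lemma}

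\begin{proof}
We use the Fermi coordinates of $\Gamma$. By Lemma~\ref{lem:tilt} with $f=0$, the function $|\xi|+\e|D'u|^2$ tends to zero in $L^1(B\times(-\rho,\rho))$. Moreover,
\[
 e-|\partial_t\Theta(u)|=\e\Psi+\frac{(\e|u_t|-\psi)^2}{2\e},\qquad
 \frac{(\e|u_t|-\psi)^2}{2\e}\le|\xi+\e\Psi| .
\]
So both of these quantities tend to zero in $L^1$. Passing to a subsequence, choose $t_0\in(0,\rho)$ such that $u_j(\cdot,\pm t_0)\to u_\pm$ in $L^1(B)$. Then
\[
 m\sigma_W|B|=\lim_{j\to\infty}\int_B\int_{-t_0}^{t_0}|\partial_t\Theta(u_j)|\,dt\,dx .
\]

Fix $R>0$, and let $I_j(x)=\{t:|t-f_j(x)|\le R\e_j\}$. By hypothesis, the complement of these intervals contributes at most $C/R$. The functions $z\mapsto u_j(x,f_j(x)+\e_jz)$ are bounded in $C^{1,\alpha}([-R,R])$. Along a further subsequence, for a.e.\ $x$, each of their limits satisfies $|v'|=\psi(v)$. Such a limit is monotone: if $v'$ vanishes at one point, then $v\equiv\pm1$ by Gr\"onwall's inequality. Therefore
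\[
 \int_{I_j(x)}|\partial_t\Theta(u_j)|\,dt-\Big|\int_{I_j(x)}\partial_t\Theta(u_j)\,dt\Big|\to0
\]
for a.e.\ $x$, and these differences are bounded by a constant depending on $R$. By dominated convergence,
\[
 m\sigma_W|B|\le|\Theta(u_+)-\Theta(u_-)|\,|B|+C/R .
\]
Let $R\to\infty$. Since $m\ge1$ and $\Theta(1)-\Theta(-1)=\sigma_W$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $\Gamma$ be compact and strictly $F$-stable, and let $\rho$ be sufficiently small. If $\mu_j(\{2\rho<|t|<4\rho\})=O(\e_j)$, then $\int_{\{|t|<2\rho\}}|t|\,d\mu_j=O(\e_j)$.
\end{lemma}

\begin{proof}
Let $L\phi=\lambda_1\phi$ with $\phi>0$ and $\lambda_1>0$. Put $\beta(t)=(t^2+\e^2)^{1/2}$. Let $\chi(t)$ be a cutoff equal to one for $|t|\le2\rho$ and supported in $\{|t|<4\rho\}$. In \eqref{eq:stress}, take
\[
 Y=\chi^2\big(\beta'\phi\,\partial_t-\beta\,a_0\nabla\phi\big).
\]
The terms containing $\chi'$ are $O(\e)$ by hypothesis. We list the others, omitting the factor $\chi^2$.

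By \eqref{eq:vertical}, the vertical part contributes
\[
 \beta''\phi(\xi+\e A'\cdot D'u)-\e\beta'u_tA'\cdot\nabla\phi+\beta'\phi(l_te+\e\Psi_t).
\]
By \eqref{eq:Psi}, the horizontal part contributes
\[
 -\beta e\dv_\Gamma(a_0\nabla\phi)+\e\beta'u_t\,a_0[\nabla\phi,D'u]+O\big(\e|D'u|^2+(t^2+\e)e\big).
\]
We also have $l_t=\gamma_0t+O(t^2)$, $|t\beta'-\beta|\le\e$, and
\[
 u_tA'=u_t\,a_0D'u+O\big(|D'u|^2+|t||Du||D'u|\big).
\]
So the terms linear in $D'u$ cancel, and the terms multiplying $e$ combine to $\beta L\phi$. Since $\xi\ge-C\e$, $\beta''\ge0$ and $\int\beta''dt\le2$, we obtain
\[
 \lambda_1\int\chi^2\phi\,\beta e\le C\int\chi^2\big(\e|D'u|^2+t^2e\big)+C_\rho\e
 \le C\int\chi^2t^2e+C_\rho\e .
\]
The last step is Lemma~\ref{lem:tilt}, and $C$ does not depend on $\rho$. As $t^2\le4\rho\beta$ on $\spt\chi$, the last integral is absorbed when $\rho$ is small.
\end{proof}

Suppose that $\ind(u_j)\le I$. After passing to a subsequence, there is a set $\cP$ of at most $I$ points such that every other point has a neighborhood in which $u_j$ is stable for all large $j$. Indeed, by a diagonal argument we may assume that each ball of a countable base is eventually stable or eventually unstable. If $I+1$ points lay in no stable ball, we would find $I+1$ disjoint unstable balls. Thus (S) holds for large $j$ on every compact set disjoint from $\cP$. This is our only use of the index bound.

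\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $\Gamma$ is two-sided. We show that the hypothesis of Lemma~\ref{lem:one} holds along a subsequence. As there is no positive Jacobi field, $\Gamma$ is either unstable, or compact and strictly stable.

\emph{The unstable case.} Here (a) holds. Points have zero capacity in $\Gamma$, since $k\ge2$. So $\Gamma\setminus\cP$ is connected and unstable, and remains so after removing one more point. Choose a smooth connected domain $D_0\Subset\Gamma\setminus\cP$ with nonempty boundary on which $L$ has a negative first eigenvalue. Then (U) holds for small $d_0$. Dirichlet eigenvalues decrease strictly as the domain grows, so we can choose a slightly larger domain $D'$ on which zero is not an eigenvalue.

Take $\rho$ small and $\kappa=\e_j$. By \eqref{eq:limit}, the standing assumptions of Section~4 hold for large $j$, and $\fE(0,0)\to0$. Proposition~\ref{prop:trap} gives the required functions $f_j$.

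\emph{The strictly stable case.} By Lemma~\ref{lem:stable}, we can take $f_j=0$ once we show that $\mu_j(U_1)=O(\e_j)$, where
\[
 U_r=\{(1+r)\rho<|t|<(5-r)\rho\},\qquad 0\le r\le1 .
\]

Under (b), $u_j$ has no zeros in $U_0$ for large $j$. On a component of $U_0$ we may assume $u_j>0$. Let $\zeta$ be a cutoff between $U_1$ and $U_0$. Testing \eqref{eq:AC} with $\zeta^2(1/u-1)$ and using Young's inequality gives
\[
 \int\zeta^2\Big(\frac{\e F(y,Du)^2}{2u^2}+\frac{(1-u^2)(1-u)}\e\Big)\le C\e\int|D\zeta|^2 .
\]
The left side is at least $\mu_j(U_1)$, since $(1-u^2)(1-u)\ge W(u)$.

Under (a), choose $\rho$ such that $\overline U_0\cap\cP=\emptyset$. Put $x(r)=\mu_j(U_r)+\e_j$, so that $x(0)\to0$ as $j\to\infty$. Apply Lemma~\ref{lem:level} with $f=0$, $O=U_r$ and $O'=U_{r+\delta/2}$. Since $|\tau|\ge\rho$ there, \eqref{eq:MS} gives $\cH^k(S^*)^{(k-1)/k}\le C\delta^{-N}x(r)$. By Lemma~\ref{lem:transfer},
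\[
 x(r+\delta)\le C\delta^{-N}\big(x(r)^{1+1/n}+\e_j\big).
\]
The iteration in Proposition~\ref{prop:trap} now gives $x(1)\le C\e_j$.

In all cases, Lemma~\ref{lem:one} yields $m=1$ and $u_+=-u_-$.

Suppose finally that $\Gamma$ is one-sided. Lift $u_j$ to the double cover of a tubular neighborhood of $\Gamma$ that contains $\widetilde\Gamma$. Under (a), the lifts are locally stable outside the finite preimage of $\cP$. Under (b), their nodal sets converge to $\widetilde\Gamma$. So the argument above applies and gives $u_+=-u_-$. But the lifts are invariant under the deck transformation, which exchanges the two sides of $\widetilde\Gamma$. Hence $u_+=u_-$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Since $V$ is rectifiable, $\|V\|$-a.e.\ point $y_0$ has the following properties. It does not belong to $\cP$. The varifold $V$ has a tangent plane at $y_0$, with finite positive multiplicity. Finally, some $C^1$ hypersurface $\Gamma_0\ni y_0$ tangent to this plane satisfies $\|V\|(B_s(y_0)\setminus\Gamma_0)=o(s^k)$.

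Dilate normal coordinates at $y_0$ by $1/s$. The solutions become solutions with parameter $\e_j/s$ for a pair $(g_s,F_s)$, which converges smoothly to a constant pair as $s\to0$. For the constant pair, take $\Gamma$ to be the tangent plane, $(x,t)$ its linear Fermi coordinates, and $D_0\Subset D'$ balls centered at the origin. The operator $L$ has constant coefficients and no zeroth-order term. Write the dilated $\Gamma_0$ as the graph of $h$.

Let $\mu^s$ be the limit of the dilated energy measures. As $s\to0$, it converges to a positive multiple of $\cH^k\llcorner\Gamma$, and $\mu^s(\overline\Omega_0\setminus\{t=h\})\to0$. Also $\sH(0)\to0$ smoothly. We can therefore choose $E_0$, and then fix $s$ so small that the following holds. For every small $\kappa>0$ and all sufficiently large $j$, the assumptions of Section~4 are satisfied in case (R), and $\fE(0,0)\le\eta_1$.

Apply Proposition~\ref{prop:trap}, and let $j\to\infty$ and then $\kappa\to0$. A subsequence of the resulting functions converges in $C^6$ to a function $f$ with $\sH(f)=0$ in $D_1$, and $\mu^s(\Omega_1\setminus\Sigma_f)=0$. So near $y_0$, the varifold $V$ is supported in a smooth $F$-minimal hypersurface $\Sigma$. Let $\theta$ be its multiplicity on $\Sigma$. For vector fields $Y$ tangent to $\Sigma$, stationarity reads
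\[
 \int_\Sigma\theta\dv_\Sigma\big(F(y,\nu)Y\big)\,d\cH^k=0 .
\]
Hence $\theta$ is constant near $y_0$, and $y_0\in\reg V$.

If $\Gamma$ is a component of $\reg V$, apply Theorem~\ref{thm:main} in the open set $\Omega=M\setminus(\spt\|V\|\setminus\Gamma)$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ric}]
By \cite{HT,TW,Gua}, the limit $V$ is a stationary integral varifold, the energy measures converge to $\sigma_W\|V\|$, and the singular set is closed and has dimension at most $n-8$. Together with the monotonicity formula, this provides cutoffs $\zeta_i$ that vanish near the singular set, tend to one on $\reg V$, and satisfy $\int|\nabla\zeta_i|^2d\|V\|\to0$.

Let $\Gamma$ be a component of $\reg V$. The lift of $\zeta_i$ has compact support in $\widetilde\Gamma$, and its second variation is
\[
 \int_{\widetilde\Gamma}|\nabla\zeta_i|^2-\big(|\II|^2+\operatorname{Ric}(\nu,\nu)\big)\zeta_i^2 .
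\]
This is negative for large $i$. Thus $\widetilde\Gamma$ has no positive Jacobi field, and Theorem~\ref{thm:reg} applies.
\end{proof}

\begin{remark}\label{rem:sharp}
The index bound in (a) cannot be dropped. The equator of the round sphere is unstable, and is a limit interface of multiplicity two \cite[Example~1]{GMN}.

The hypothesis on Jacobi fields cannot be dropped either, even for stable solutions and a strictly area-minimizing $\Gamma$. Take $F=|\cdot|_g$ and $\Omega=\mathbb T^{n-1}\times(-1,1)$, with
\[
 g=h(t)^{2/(n-1)}dx^2+dt^2,\qquad h(t)=1+e^{-1/t^2}\big(2+\sin t^{-3}\big).
\]
The slice at height $t$ has area proportional to $h(t)$. The function $h$ has its strict minimum at $0$, and has strict local minima $t_i\downarrow0$.

Fix $m\ge2$. A function of $t$ with values $\pm1$ and jumps exactly at $t_{i+1},\dots,t_{i+m}$ is an isolated $L^1$-local minimizer of the $\Gamma$-limit of
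\[
 \int_{-1}^1\Big(\frac\e2u'^2+\frac{W(u)}\e\Big)h\,dt .
\]
The argument of Kohn and Sternberg \cite{KS} gives local minimizers of this functional which converge to that function, with convergence of the energies. They solve \eqref{eq:AC} in $\Omega$. They are stable there, because horizontal derivatives only increase $Q_u$. A diagonal sequence with $i\to\infty$ satisfies \eqref{eq:limit} with multiplicity $m$ on $\Gamma=\{t=0\}$, where the constants are positive Jacobi fields.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bel} C. Bellettini, \emph{Multiplicity-1 minmax minimal hypersurfaces in manifolds with positive Ricci curvature}, arXiv:2004.10112.

\bibitem{Bou} G. Bouchitt\'e, \emph{Singular perturbations of variational problems arising from a two-phase transition model}, Appl. Math. Optim. 21 (1990), 289--314.

\bibitem{CL} L. Chen and J. Lan, \emph{Multiplicity one for strictly stable anisotropic Allen-Cahn minimal hypersurfaces}, arXiv:2610.06981.

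\bibitem{CM} O. Chodosh and C. Mantoulidis, \emph{Minimal surfaces and the Allen--Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates}, Ann. of Math. 191 (2020), 213--328.

\bibitem{DKWY} M. del Pino, M. Kowalczyk, J. Wei and J. Yang, \emph{Interface foliation near minimal submanifolds in Riemannian manifolds with positive Ricci curvature}, Geom. Funct. Anal. 20 (2010), 918--957.

\bibitem{DRP} A. De Rosa and A. Pigati, \emph{Anisotropic min-max via phase transitions}, arXiv:2512.07039.

\bibitem{FCS} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of nonnegative scalar curvature}, Comm. Pure Appl. Math. 33 (1980), 199--211.

\bibitem{FSS} E. Florit-Simon and J. Serra, \emph{On stable solutions to the Allen-Cahn equation with bounded energy density in $\mathbb R^4$}, arXiv:2509.02739.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

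\bibitem{Gua} M. A. M. Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. 108 (2018), 91--133.

\bibitem{GMN} M. A. M. Guaraco, F. C. Marques and A. Neves, \emph{Multiplicity one and strictly stable Allen-Cahn minimal hypersurfaces}, arXiv:1912.08997.

\bibitem{HT} J. E. Hutchinson and Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. Partial Differential Equations 10 (2000), 49--84.

\bibitem{JZ} X. Jiao and W. Zou, \emph{Morse index and multiplicity one in one-parameter anisotropic min--max theory}, arXiv:2612.00891.

\bibitem{KS} R. V. Kohn and P. Sternberg, \emph{Local minimisers and singular perturbations}, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989), 69--84.

\bibitem{LLW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei and K. Wu, \emph{Sheeting property and rigidity for stable solutions to the Allen--Cahn equation}, arXiv:2610.08499.

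\bibitem{LZ} Z. Long and W. Zou, \emph{On the Allen--Cahn equation}, arXiv:2610.28080.

\bibitem{MS} J. H. Michael and L. M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$}, Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981), 741--797.

\bibitem{Ton} Y. Tonegawa, \emph{On stable critical points for a singular perturbation problem}, Comm. Anal. Geom. 13 (2005), 439--459.

\bibitem{TW} Y. Tonegawa and N. Wickramasekera, \emph{Stable phase interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew. Math. 668 (2012), 191--210.

\bibitem{WW} K. Wang and J. Wei, \emph{Finite Morse index implies finite ends}, Comm. Pure Appl. Math. 72 (2019), 1044--1119.

\end{thebibliography}

\end{document}
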